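# Uniform virtual linearity of arithmetic hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

A. Statements of the main results
B. Introduction

1. Review of arithmetic lattices and their hyperplanes
2. Slabs and tame families
3. Random cells
4. Periodic palettes
5. Three palettes suffice
6. Proof of the Embedding Theorem and its corollaries

## A. Statements of the main results

Fix $n\ge4$. A *standard lattice* is a cocompact arithmetic lattice of simplest type in $SO(n,1)$; see 1.1. For even $n$, every cocompact arithmetic lattice is standard.

**A1. Embedding Theorem.** *There is a finitely generated right-angled Artin group $A_n$, depending only on $n$, such that every standard lattice in $SO(n,1)$ has a subgroup of finite index which embeds in $A_n$. The embedding can be chosen quasi-isometric.*

**A2. Corollary** (Uniform virtual linearity). *There is $N=N(n)$ such that every standard lattice in $SO(n,1)$, whatever its field of definition, has a subgroup of finite index which embeds in $SL_N(\mathbb Z)$.*

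**A3. Corollary.** *There is a pure braid group which contains a subgroup of finite index of every standard lattice in $SO(n,1)$.*

## B. Introduction

A standard lattice is defined over a totally real field $F$. Restriction of scalars represents it, virtually, by integer matrices of size $(n+1)[F:\mathbb Q]$. In the spirit of Thurston's question on the linear dimension of 3-manifold groups [Ki, Problem 3.33], we ask:

(\*) Can the size of the matrices be bounded independently of $F$?

For $Sp(n,1)$ the answer is no. By superrigidity [Co], [GS], an integral representation with infinite image virtually extends to the restriction of scalars. This is an almost $\mathbb Q$-simple group whose dimension is proportional to $[F:\mathbb Q]$.

Standard lattices have other integral representations. Bergeron, Haglund and Wise [BHW], using special cube complexes [HW], embedded each of them virtually in a right-angled Coxeter group, and hence virtually in a right-angled Artin group. Han and Jiang [HJ] recently treated manifolds with asymptotically geodesic hypersurfaces. These constructions use a generator for each hyperplane of a special cover, so the target depends on the lattice. A stronger form of (\*) is:

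(\*\*) Is there one right-angled Artin group which serves for all standard lattices in $SO(n,1)$?

For a fixed field one can place all the quadratic forms inside one larger form, as is done over $\mathbb Q$ in [ALR]. The difficulty is to let the field vary. Bounded dimension alone does not give a common target: there is no universal two-dimensional right-angled Artin group, for subgroups [KK1] or for quasi-isometric embeddings [BBP].

We answer both questions affirmatively. We give no bound on the index of the subgroup.

The homomorphism records the hypersurfaces crossed by a loop, as in [CW]. We need a bounded number of systems of embedded hypersurfaces, with certain pairs of systems disjoint, such that every geodesic crosses a chain of them. We obtain them as boundaries of clusters of sparse random convex sets. This idea comes from fractal percolation and loop soups [CCD], [SW]; compare also [BJST]. The binary trees in Section 2 are a familiar renormalization device, see [Ra].

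Two problems arise. First, a geodesic may lie in many rational hyperplanes at once. Section 3 deals with this by selecting the cells of random arrangements in place of the hyperplanes themselves. Second, the pattern must be periodic, and the covers in which the random choices are independent are too large for a union bound. Sections 4 and 5 show that the exceptional geodesics branch very slowly, so that two further patterns take care of them.

## 1. Review of arithmetic lattices and their hyperplanes

**1.1.** Let $q$ be a quadratic form on $F^{n+1}$, of signature $(n,1)$ at one real place and definite at the others. A cocompact lattice commensurable with $SO(q,\mathcal O_F)$ is called standard. Put $X=\mathbb H^n$, $G=SO_0(n,1)$ and $H=SO_0(n-1,1)$. We may assume that our lattice $\Gamma$ lies in $G\cap SO(q,\mathcal O_F)$, and that its nontrivial elements move every point of $X$ by more than $1$.

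A constant is *universal* if it depends only on $n$.

**1.2. Theorem** [BHW]. *Quasiconvex subgroups of $\Gamma$ are separable.*

We use two standard consequences, for a subgroup $\Gamma'$ of finite index.

(a) Take a locally finite $\Gamma'$-invariant collection of subsets of $X$ with quasiconvex stabilizers, and $T>0$. Then distinct members at distance at most $T$ are inequivalent under some subgroup of finite index.

(b) If $H_0$ has finite index in a quasiconvex subgroup $H_1$, then some subgroup of finite index in $\Gamma'$ meets $H_1$ inside $H_0$.

**1.3. Theorem** [MS]. *The invariant probability measures on a sequence of distinct closed $H$-orbits in $\Gamma\backslash G$ converge to the Haar measure.*

This is the Mozes–Shah theorem for $H$, which is generated by unipotents, is a maximal connected subgroup, and has finite index in its normalizer.

A hyperplane is *transversal* to a geodesic $\gamma$ at $t$ if it lies strictly between the hyperplanes orthogonal to $\gamma$ at $\gamma(t)$ and $\gamma(t+1)$, and separates them.

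**1.4. Proposition.** *There is a universal $\kappa\in(0,1]$ such that every $\Gamma$ preserves a locally finite set $\mathcal W$ of $F$-rational hyperplanes satisfying, for some $\Lambda\ge1$:*

- *(W1) at most $\Lambda$ of them meet any ball of radius $10$;*
- *(W2) for every $\gamma$ and $t$, at least $\kappa\Lambda$ of them are transversal to $\gamma$ at $t$.*

*Proof.* Rational hyperplanes are dense in the space $G/H$ of co-oriented hyperplanes, and each gives a closed $H$-orbit. So they form infinitely many $\Gamma$-orbits. Let $\mu_j$ be the counting measures of distinct orbits. By 1.3 and unfolding, there are $\lambda_j>0$ such that $\mu_j/\lambda_j$ converges on $C_c(G/H)$ to the invariant measure $\mu$.

Fix nonnegative $\varphi_1,\varphi_2\in C_c(G/H)$ as follows. The first is at least $1$ on the hyperplanes meeting a fixed ball of radius $10$. The second is nonzero, at most $1$, and supported on the positively co-oriented hyperplanes transversal to a fixed geodesic at $0$. Since $\Gamma$ is cocompact and preserves $\mu_j$, the convergence is uniform on the $G$-translates of $\varphi_1,\varphi_2$. For large $j$, take $\Lambda=2\lambda_j\mu(\varphi_1)$ and $\kappa=\mu(\varphi_2)/4\mu(\varphi_1)$. ∎

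The members of $\mathcal W$ are called *walls*. After passing to a congruence subgroup, no element of $\Gamma$ reverses a wall. We then choose integral normal vectors $v_W$ equivariantly, all with the same value of $q$.

The next lemma is the usual count of primes, as in [Bo].

**1.5. Lemma.** *There is $k=k(\Gamma,\mathcal W)$ with the following property. Given $N\ge2$ orbits of pairs of distinct walls at distance at most $T\ge2$, there is a normal subgroup of index at most $(NT)^k$ under which the two walls of each pair are inequivalent.*

*Proof.* Translate a pair $W,W'$ so that both walls are within $T+C$ of a base point. The coordinates of $v_W-v_{W'}\neq0$ are $O(e^T)$ at the first place and bounded at the definite places. So only $O(T)$ rational primes divide this vector. Some prime $p=O((NT)^2)$ therefore divides none of the $N$ vectors. Take the principal congruence subgroup of level $p$. ∎

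## 2. Slabs and tame families

**2.1.** Fix a $\Gamma$-invariant $1$-separated set $V\subset X$ such that every point is within $1$ of $V$. An *animal* is a finite subset of $V$ which is connected under the relation $d\le10$. At most $C_0^N$ animals with at most $N$ points contain a given point, where $C_0$ is universal.

A *family* is a locally finite indexed collection of closed convex subsets of $X$. Its *clusters* are the components of its union. A member is *near* a set if it comes within distance $10$ of that set.

**2.2. Slabs.** In the upper half-space let $S=\{1\le|z|\le2\}$. Its *faces* are the two hemispheres, its *centre* is $(0,\dots,0,1)$, and its *core* is the set of its points of height at least $1/100$. A *slab* is an isometric image of $S$. The core lies within distance $7$ of the centre. A family *crosses* a slab if a path in its union joins the two faces.

Suppose a path in $S$ joins the faces and misses the core. Choose points on it with $|z|=5/4$ and $|z|=7/4$, and let $x_1,x_2$ be their vertical projections to the boundary. The path joins the faces of each of the slabs
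$$S_i=\{1/50\le|z-x_i|\le1/25\},$$
which we call the *children* of $S$. Their centres are within distance $6$ of the centre of $S$.

The half-balls $B_i=\{|z-x_i|\le1/10\}$ are disjoint and lie in $S$. A geodesic arc of height less than $1/100$ has Euclidean diameter less than $1/50$. Hence
$$\text{a convex set which meets }S_i\text{ and misses the core of }S\text{ lies in }B_i.\tag{1}$$

**2.3. Crossing trees.** Let a family cross a slab, and fix a crossing path. Starting with this slab, build a binary tree. A slab is a *leaf* if some member meets its core. Otherwise give it two children, using the fixed path. The tree is finite, since the path is compact.

At each leaf choose a member meeting its core. By (1), applied to last common ancestors, different leaves receive different members. If the root is not a leaf, all these members lie inside the root slab.

Replace the centre of each slab by a nearest point of $V$. A connected subtree with $N$ nodes then gives an animal with at most $N$ points. The members chosen at the leaves lying in this subtree are near that animal.

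**2.4. Definitions.** Let $\theta=10^{-3}$. From now on $L$ is a large integer. How large may depend on $\Gamma$, $\mathcal W$ and all other constants.

A *window* is a geodesic segment $\sigma=[x,y]$ with $x,y\in V$ and length in $[L-2,L+2]$. We parametrize it by arc length from $x$. Its *marks* are the points $\sigma(i)$ for integers $0\le i\le L-2$. The slab $S(i)$, with centre $\sigma(i)$, consists of the points whose projection to the line of $\sigma$ has parameter in $[i,i+\log2]$. These slabs are disjoint.

A family is *tame* if, for every $N\ge L^2$, fewer than $\theta N$ members are near any animal which has at most $N$ points and diameter at most $\sqrt L$.

A family is *sparse along $\sigma$* if, for every $N\ge L$, fewer than $\theta N$ members are near any animal which has at most $N$ points, contains $x$, and lies within $\sqrt L$ of $\sigma$.

**2.5. Lemma.** *Let $\mathcal F$ be the union of one or two tame families.*

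*(a) The clusters of $\mathcal F$ are quasiconvex.*

*(b) Suppose these families are sparse along $\sigma$. Then at most $L/100$ of the slabs $S(i)$ are crossed by $\mathcal F$ while no member meets their core.*

*Proof.* For a node $v$ of a crossing tree, let $n_j(v)$ count the nodes at depth at most $j$ below $v$, including $v$. Call $(v,j)$ *leafy* if at least a quarter of these nodes are leaves. The truncated tree has $(n_j+1)/2$ terminal nodes. Therefore
$$n_{j+1}(v)>\tfrac32\,n_j(v)\quad\text{if }(v,j)\text{ is not leafy}.\tag{2}$$

Let $d$ be the least integer with $(3/2)^d\ge L^2$. For $j\le2d$, the animal of the truncated tree has diameter $O(\log L)\le\sqrt L$. So, by tameness, a leafy pair with $j\le2d$ has $n_j(v)<L^2$.

We claim that $n_d(v)<(3/2)^d$ for every $v$. Otherwise take a counterexample none of whose proper descendants is a counterexample. No pair $(v,j)$ with $d\le j<2d$ is leafy, so (2) gives $n_{2d}(v)>(3/2)^dn_d(v)$. The claim for the descendants at depth $d$ gives the opposite inequality. This proves the claim.

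By (2), for every node $v$ there is now a leafy pair $(v,j)$ with $j<d$.

(a) Apply this to the subfamily forming a cluster $K$. Every slab crossed by $K$ has a point of $K$ within $O(\log L)$ of its centre. Take the slabs along a geodesic joining two points of $K$.

(b) For each slab in question take a leafy truncation of depth less than $d$. Suppose these have $N'$ nodes in all. By 2.3 their leaves give at least $N'/4$ distinct members. Adding points of $V$ nearest to the marks, we get one animal with at most $L+N'$ points, lying within $\sqrt L$ of $\sigma$. Hence $N'/4<2\theta(L+N')$, and so $N'<L/100$. ∎

## 3. Random cells

**3.1. Constants.** Choose universal constants as follows:
$$0<\rho\le\tfrac1{100},\quad C_0(e\rho/\theta)^\theta\le e^{-2},\qquad \beta=\frac{\kappa\rho}4,\qquad \eta=\frac{\beta^2}{1280}.$$
Choose an integer $t_0$ with $4e^{-\beta t_0}\le1/100$. Put $\varepsilon=\eta/10t_0$, and choose an integer $D$ with $\varepsilon D\ge3n+1$.

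Suppose members of a family are selected independently, and the expected number selected near any point is at most $\rho$. The probability that at least $\theta N$ are selected near a given animal with at most $N$ points is at most $(e\rho/\theta)^{\theta N}$. Summing over animals and over $N$ gives
$$\Pr(\text{not sparse along }\sigma)\le e^{-L},\qquad \Pr(\text{tameness fails at a given point of }V)\le e^{-L^2}.\tag{3}$$

By 1.5 we may replace $\Gamma$ by a subgroup of finite index so that distinct walls meeting a common ball of radius $t_0+10$ lie in distinct $\Gamma$-orbits. The group $\Gamma$ is now fixed. Put $m=\lceil\Lambda/\rho\rceil$, so that $\rho/2\le\Lambda/m\le\rho$.

**3.2. Arrangements and cells.** A *labelling* is a map $\lambda:\mathcal W\to\mathbb Z/m$. For each function $c:\mathcal W/\Gamma\to\mathbb Z/m$ it defines an *arrangement*
$$\mathcal W_c=\{W:\lambda(W)=c(\Gamma W)\}.$$
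Let $M$ be the number of functions $c$. It does not depend on $L$.

A *cell* is an index $c$ together with the closure of a component of $X\setminus\bigcup\mathcal W_c$. Cells are convex.

The point of using all $c$ at once is the following fact, valid for **every** labelling:

(I) For uniformly random $c$, walls in distinct $\Gamma$-orbits belong to $\mathcal W_c$ independently, each with probability $1/m$.

If $k_c$ walls of $\mathcal W_c$ meet a given ball of radius $10$, then at most $2^{k_c}$ cells of $\mathcal W_c$ meet it. By (I) and (W1),
$$\frac1M\sum_c4^{k_c}\le(1+3/m)^\Lambda\le2.\tag{4}$$
In particular, at most $2M$ cells are near any point.

**3.3. Definition.** A family of cells is *good* on a window $\sigma$ if:

- (G1) it is sparse along $\sigma$;
- (G2) at most $L/20$ marks have a member near them;
- (G3) for some $i\in[L/3,2L/3]$, the interior of some member meets every path joining the faces of $S(i)$.

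Otherwise it is *bad* on $\sigma$. Goodness depends only on the members within $\sqrt L+10$ of $\sigma$.

**3.4. Proposition.** *For each window $\sigma$ there is a function $\Phi_\sigma\ge0$ of the labels of the walls within $\sqrt L+10$ of $\sigma$, with the following properties.*

*(a) For independent uniform labels, $\mathbb E\,\Phi_\sigma\le e^{-2\varepsilon L}$.*

*(b) Fix a labelling all of whose arrangements are tame, and select its cells independently with probability $\eta/M$. Then the selected family is bad on $\sigma$ with probability at most $\Phi_\sigma$.*

*Proof.* We treat the three conditions in turn.

*Condition (G1).* By (4), the expected number of selected cells near a point is at most $2\eta\le\rho$. By (3), (G1) fails with probability at most $e^{-L}$.

*Condition (G2).* Let $J=[i,j]$ be an interval of $|J|$ marks. Let $u(J)$ be the proportion of arrangements having no wall transversal to $\sigma$ at any integer $t\in[i+10,j-11]$. Such a wall prevents a cell from being near both ends of $J$. By Cauchy–Schwarz and (4),
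$$\#\{\text{cells near both ends of }J\}\le2M\sqrt{u(J)}.\tag{5}$$
By (W2) and Jensen's inequality, for random labels,
$$\mathbb E\sqrt{u(J)}\le e^{-\beta(|J|-21)}\le2e^{-\beta|J|}.$$
The variables $u(J)$ of disjoint intervals depend on disjoint sets of walls.

By convexity, the marks near a given cell form an interval. Suppose (G2) fails. A minimal subcover by intervals of selected cells splits into two systems of disjoint intervals. One of these contains more than $L/40$ marks, and its intervals belong to distinct cells. So, given the labels, (G2) fails with probability at most
$$g=\sum_{\{J_1,\dots,J_r\}}\ \prod_{l=1}^r2\eta\sqrt{u(J_l)},$$
where the sum is over systems of disjoint intervals containing at least $L/40$ marks. Independence gives
$$\mathbb E\,g\le e^{-\beta L/80}\Big(1+4\eta\sum_{t\ge1}e^{-\beta t/2}\Big)^L\le e^{-\beta L/80+8\eta L/\beta}=e^{-\beta L/160}.$$

*Condition (G3).* First, if $\mathcal W_c$ does not cross $S(i)$, then the interior of one of its cells separates the faces of $S(i)$. To see this, add to $\bigcup\mathcal W_c$ the two closed half-spaces on either side of the slab. They lie in different components of the resulting set. A regular level set of a smooth function gives a properly embedded hypersurface which avoids this set and separates the half-spaces. Since $X$ is simply connected, one component of the hypersurface already separates them. That component lies in the interior of a cell.

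Assume now that all arrangements are tame and sparse along $\sigma$. There are at least $M(L/3-1)$ pairs $(c,i)$ with $i\in[L/3,2L/3]$. We discard three kinds of pairs.

1. Those for which a wall of $\mathcal W_c$ meets the core of $S(i)$. By (I) there are at most $\rho ML\le ML/100$.
2. The other pairs for which $\mathcal W_c$ crosses $S(i)$. By 2.5(b) there are at most $ML/100$. For each pair left after this step, choose a separating cell. It meets $\sigma$ inside $S(i)$.
3. Those whose chosen cell is near $\sigma(i+t_0)$. For $J=[i,i+t_0]$ the walls defining $u(J)$ lie in distinct orbits, so (I) gives $\sqrt{u(J)}\le2e^{-\beta t_0}$. By (5) there are at most $ML/100$ such pairs.

At least $ML/4$ pairs remain. By convexity, a cell is chosen for at most $t_0$ of them. So there are at least $ML/4t_0$ distinct separating cells, and (G3) fails with probability at most $e^{-\eta L/4t_0}$.

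Finally, put
$$\Phi_\sigma=\mathbf 1_{\{\text{some arrangement is not sparse along }\sigma\}}+e^{-L}+g+e^{-\eta L/4t_0}.$$
This satisfies (b). By (3) the first term has mean at most $Me^{-L}$, so (a) holds for large $L$. ∎

## 4. Periodic palettes

**4.1. Definitions.** A *colour* consists of a labelling with tame arrangements and a tame family of its cells. A *palette* is a $D$-tuple of colours. A window is *good* for a palette if more than $D/2$ of its colours are good on it, and *bad* otherwise.

Given a geodesic $\gamma$, choose $x_i\in V$ within $1$ of $\gamma(iL)$. A sequence of consecutive windows $[x_i,x_{i+1}]$ obtained in this way is a *run*. An *$s$-configuration* is a set of $s$ pairwise nonconsecutive windows from a run of at most $L$ windows.

A palette is *thin* if, for each $x\in V$, at most $e^{11n\sqrt L}$ points $y$ occur in runs $[x,y],[y,z]$ with $[y,z]$ bad.

**4.2. Lemma.** *Consider finitely many independent random variables, each of whose values has probability at least $p$. Let $f_1,\dots,f_s$ be nonnegative functions of them. Suppose each $f_i$ shares at most $r$ variables with the other functions. Then*
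$$\mathbb E\prod f_i\le p^{-rs}\prod\mathbb E f_i.$$

*Proof.* Condition on all shared variables. The $f_i$ become independent, and the conditional mean of $f_i$ is at most $p^{-r}\mathbb Ef_i$. ∎

**4.3. Separated windows.** Call $\sigma_1,\dots,\sigma_s$ *separated* if for each $i$ there are two points with the following property: every convex set within $\sqrt L+10$ of both $\sigma_i$ and some other $\sigma_j$ is near one of these points.

Recall that if two points project to a geodesic $\gamma$ far on opposite sides of $\gamma(t)$, then the segment joining them passes within $1$ of $\gamma(t)$. This gives two kinds of separated systems.

(i) Configurations. For the window $[x_i,x_{i+1}]$ use the points $\gamma((i-\frac12)L)$ and $\gamma((i+\frac32)L)$.

(ii) The second windows of runs $[x,y_j],[y_j,z_j]$, where the $y_j$ are pairwise at least $10\sqrt L$ apart. Let $\gamma_j$ be the underlying geodesics. For $j\ne i$, the segment $\gamma_j[L,2L]$ projects to $\gamma_i$ at parameters at most $L-4\sqrt L$, since otherwise $d(y_i,y_j)\le8\sqrt L+O(1)$. So we may use the point $\gamma_i(L-2\sqrt L)$.

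Take $D$ independent random labellings, and select cells independently as in 3.4. For fixed $s$, large $L$ and separated windows,
$$\mathbb E\Big[\mathbf 1_{\{\text{all arrangements are tame}\}}\Pr(\sigma_1,\dots,\sigma_s\text{ are all bad}\mid\text{labels})\Big]\le e^{-3nsL}.\tag{6}$$
Here independence is needed only among the walls and cells within $\sqrt L+10$ of the windows.

Indeed, in each colour a window shares at most $4M$ cells and $2\Lambda$ walls with the other windows. Specify at least $D/2$ bad colours for each window, in at most $2^{Ds}$ ways. In each colour apply 4.2 first to the selection of cells, and then to the functions $\Phi_{\sigma_i}$. By 3.4, the left side of (6) is at most $Ce^{-\varepsilon DsL}$, with $C$ independent of $L$. Now use $\varepsilon D\ge3n+1$.

**4.4. Proposition.** *For each $a>0$ there are $b>0$ and an integer $s$, independent of $L$, such that the following holds for large $L$. Let $\mathcal C$ be a set of $s$-configurations contained in at most $e^{aL}$ orbits of $\Gamma$. Then there is a thin palette, invariant under a subgroup of index at most $e^{bL}$, for which every configuration in $\mathcal C$ contains a good window.*

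*Proof.* We may assume $\mathcal C$ is $\Gamma$-invariant. Call the following convex sets *test sets*:

- the balls of radius $3L$ about points of $V$;
- for each configuration in $\mathcal C$, the $(\sqrt L+12)$-neighbourhood of the segment joining its first and last vertices.

Each has diameter at most $2L^2$ and is covered by $e^{3nL}$ balls of radius $10$. Below, the constants in $O(L)$ depend on $a$, $\Gamma$ and $\mathcal W$, but **not on $s$**.

*Labels.* By 1.5 there is a normal subgroup $\Gamma_1$ of index $e^{O(L)}$ under which distinct walls meeting a common test set are inequivalent. For each of the $D$ colours, label the $\Gamma_1$-orbits of walls independently and uniformly. Then $\Gamma_1$ preserves each arrangement.

*Separating the cells.* For cells $R,R'$ of one arrangement, let $\delta(R,R')\in\mathbb Z^{\mathcal W/\Gamma_1}$ be the signed sum of the orbits of the walls of that arrangement which separate $R$ from $R'$. This is additive and $\Gamma_1$-invariant.

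Suppose $R\neq R'$ meet a common test set. Every separating wall meets that set too, by convexity. So $\delta(R,R')$ is nonzero and has entries $0,\pm1$. By (4), only $e^{O(L)}$ vectors arise in this way.

Choose a prime $p=e^{O(L)}$ larger than their number. A random linear form modulo $p$ vanishes on a given one of them with probability $1/p$, so some form $\phi$ vanishes on none. For each of the $DM$ arrangements,
$$g\mapsto\phi(\delta(R,gR))$$
is a homomorphism $\Gamma_1\to\mathbb Z/p$ which does not depend on $R$. Let $\Gamma_2$ be the intersection of the kernels. Distinct cells meeting a common test set are $\Gamma_2$-inequivalent.

The group $\Gamma_2$ depends on the labels, but $[\Gamma:\Gamma_2]\le e^{bL}$ with $b$ independent of the labels, of $L$ and of $s$. Fix an integer $s>a+b$.

*Selection.* In each colour, select the $\Gamma_2$-orbits of cells independently with probability $\eta/M$. Within each test set the labels are independent, and so are the selections given the labels. Hence (3) and (6) apply there. By (3), some arrangement or selected family fails to be tame with probability at most $e^{O(L)-L^2}$.

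If thinness fails at $x$, then $s$ of the offending points $y$ are pairwise $10\sqrt L$ apart. This gives $s$ bad windows of the kind 4.3(ii). There are at most $|V/\Gamma|\,e^{2nsL}$ orbits of such systems, and at most $e^{aL}$ orbits in $\mathcal C$.

Given the labels, the probability that all windows of a system are bad is constant on each $\Gamma_1$-orbit of systems. The event itself is constant on each $\Gamma_2$-orbit. So, by (6), the probability that all arrangements are tame and some system is entirely bad is at most
$$e^{bL}\big(e^{aL}+|V/\Gamma|\,e^{2nsL}\big)e^{-3nsL}.$$
This tends to $0$, so the required palette exists. ∎

## 5. Three palettes suffice

**5.1. Theorem.** *There are $L$, an integer $T_0$, and three palettes invariant under a subgroup $\Gamma'$ of finite index, such that every run of $T_0$ windows contains a window which is good for at least two of the palettes.*

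*Proof.* We begin with a count. Suppose one or two thin palettes are invariant under a subgroup of index at most $e^{bL}$. Consider runs $x_0,\dots,x_r$ in which every window is bad for at least one of them.

Up to this subgroup, there are at most $|V/\Gamma|e^{bL}$ choices for $x_0$. Thinness leaves at most $2e^{11n\sqrt L}$ choices for each of $x_1,\dots,x_{r-1}$. There are at most $e^{nL}$ choices for $x_r$. So for fixed $r$ and large $L$, the number of orbits of such runs is at most
$$e^{(b+n+1)L}.\tag{7}$$
The exponent does not depend on $r$.

Apply 4.4 with $a=1$ and $\mathcal C$ empty. We get a thin palette $P_1$ and a constant $b_1$.

Let $b_2,s_2$ be the constants of 4.4 for $a=b_1+n+1$. From each run of $2s_2$ windows which are all bad for $P_1$, take the alternate windows. By (7) we may apply 4.4 to these configurations, and we get a thin palette $P_2$. Now every run of $2s_2$ windows contains a window good for $P_1$ or for $P_2$.

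Let $b_3,s_3$ be the constants for $a=b_1+b_2+n+1$, and put $T_0=4s_2s_3$. Consider a run of $T_0$ windows, none of them good for both $P_1$ and $P_2$. Divide it into $2s_3$ blocks of $2s_2$ windows. In every second block take the first window good for $P_1$ or $P_2$. By (7), Proposition 4.4 gives a palette $P_3$ which is good on one of the chosen windows, for every such run.

All these constants were fixed before $L$, so one large $L$ serves for the three steps. ∎

## 6. Proof of the Embedding Theorem and its corollaries

**6.1. Sheets.** Fix the $3D$ colours of 5.1. Let $I$ range over the sets of one or two colours. Let $Y_I$ be the union of the selected cells of the colours in $I$.

By cocompactness, distinct clusters of $Y_I$ are more than $3\delta$ apart, for some $\delta\in(0,1)$. Choose $\Gamma'$-invariant closed smooth neighbourhoods $N_I$ of $Y_I$, lying within $\delta$ of $Y_I$, with $N_{\{a\}}\subset\operatorname{int}N_{\{a,b\}}$ for $a\ne b$. Keep only the components $N(K)$ which contain clusters $K$.

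The components of $\partial N_I$ are the *sheets of type $I$*. Call two types *comparable* if one contains the other. Distinct sheets of comparable types are disjoint. Since $X$ is simply connected, each component of $X\setminus N(K)$ is bounded by exactly one sheet.

Let $a,b$ be colours good on a window $\sigma=[x,y]$, where $a=b$ is allowed. Let $R$ be a cell of colour $a$ as in (G3). Let $K\subset K'$ be the clusters of $Y_{\{a\}}$ and $Y_{\{a,b\}}$ containing $R$. Both meet every path from $x$ to $y$.

By (G2) and 2.5(b), $Y_{\{a,b\}}$ crosses at most $0.11L$ of the slabs $S(i)$. So there is an uncrossed slab with $i\in[L/10,L/4]$, and another with $i\in[3L/4,9L/10]$. The cluster $K'$ cannot reach their outer faces. Since $L$ is large, it follows that
$$N(K')\text{ misses }x,\ y,\text{ and all other windows of any run containing }\sigma.\tag{8}$$
Let $U$ and $U'$ be the components of $X\setminus N(K)$ containing $x$ and $y$ respectively.

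**6.2. Lemma.** *Given $T$, there is a normal subgroup $\Gamma''$ of finite index in $\Gamma'$ such that:*

*(a) distinct clusters of the same $Y_I$ at distance at most $T$ are $\Gamma''$-inequivalent;*

*(b) in the situation of 6.1, the sheets $\partial U$ and $\partial U'$ are $\Gamma''$-inequivalent.*

*Proof.* The stabilizer of a cluster acts cocompactly on it, so it is quasiconvex by 2.5(a). This applies to the clusters of the $Y_I$ and to those of the arrangements. Stabilizers of cells are quasiconvex as well. Thus (a) follows from 1.2(a).

There are finitely many $\Gamma'$-orbits of data $(\sigma,a,R)$, so for (b) it suffices to treat one. By 1.2(a), choose $\Gamma_1$ of finite index in $\Gamma'$ under which distinct cells meeting $\sigma$ are inequivalent, as are distinct clusters of an arrangement meeting $\sigma$.

Let $O\neq O'$ be the components of $X\setminus\operatorname{int}R$ containing $x$ and $y$. The boundary $\partial O$ is connected. So it lies in one cluster of the arrangement of $R$, and that cluster lies in $O$. The same holds for $O'$. These two clusters are distinct and both meet $\sigma$. Hence $(R,O)$ and $(R,O')$ are $\Gamma_1$-inequivalent.

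For $z,z'\notin K$, consider the $\Gamma_1$-translates $(R_1,O_1)$ of $(R,O)$ such that $R_1\subset K$ and exactly one of $z,z'$ lies in $O_1$. There are finitely many, since $R_1$ must meet $[z,z']$. Let $\nu(z,z')$ be their number modulo $2$.

The function $\nu$ is additive and invariant under $H_1=\operatorname{Stab}_{\Gamma_1}K$. It vanishes when $z,z'$ are joined by a path missing $K$. By the choice of $\Gamma_1$, we have $\nu(x,y)=1$.

So $g\mapsto\nu(x,gx)$ is a homomorphism $H_1\to\mathbb Z/2$, and no element of its kernel $H_0$ takes $U$ to $U'$. An element taking $\partial U$ to $\partial U'$ must preserve $K$ and take $U$ to $U'$. By 1.2(b), choose $\Gamma''\subset\Gamma_1$ with $\Gamma''\cap H_1\subset H_0$. ∎

**6.3. The homomorphism.** Apply 6.2 with $T=(T_0+1)(L+2)+2$. Let $B$ be the right-angled Artin group with one generator for each $\Gamma''$-orbit of sheets, in which two generators commute exactly when their types are not comparable.

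Each orbit of sheets is a closed two-sided hypersurface in $X/\Gamma''$. Choose collars for these hypersurfaces, disjoint whenever the types are comparable. Each collar defines a map to a circle, constant outside the collar. The product of these maps takes values in the Salvetti complex of $B$.

We obtain a homomorphism $h:\Gamma''\to B$ and an equivariant Lipschitz map $f$ from $X$ to the universal cover of the Salvetti complex. Each sheet $\Sigma$ maps into a hyperplane $\widehat\Sigma$ of this CAT(0) cube complex. The preimage of $\widehat\Sigma$ is a union of sheets in the orbit of $\Sigma$. Two points off this preimage map to opposite sides of $\widehat\Sigma$ exactly when an odd number of these sheets separate them.

**6.4. Proposition.** *The homomorphism $h$ is injective and is a quasi-isometric embedding.*

*Proof.* Take a geodesic line and a bi-infinite run along it. Let $\sigma_i$, $i\in\mathbb Z$, be the successive windows of the run which are good for at least two palettes. By 5.1, their positions differ by at most $T_0$.

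Some palette is good on both $\sigma_i$ and $\sigma_{i+1}$. Two majorities intersect, so some colour $a_i$ is good on both.

Apply 6.1 to $\sigma_i=[x,y]$ with $a=a_i$ and $b=a_{i-1}$. Let $\Sigma_{2i}$ be the sheet bounding the component of $X\setminus N(K')$ which contains $x$, and let $\Sigma_{2i+1}=\partial U'$. Choose points $p_{2i},p_{2i+1}$ where these two sheets meet $\sigma_i$. The types of the sheets $\Sigma_j$ are
$$\dots,\ \{a_{i-1},a_i\},\ \{a_i\},\ \{a_i,a_{i+1}\},\ \{a_{i+1}\},\ \dots$$
so consecutive types are comparable.

Consecutive sheets lie in different orbits. This is clear if their types differ. If the types agree, it follows from 6.2(b) for two sheets of one window, and from (8) and 6.2(a) for sheets of different windows. So $\widehat\Sigma_j$ and $\widehat\Sigma_{j+1}$ are labelled by distinct noncommuting generators, and are disjoint.

We claim that $\widehat\Sigma_j$ separates $f(p_{j-1})$ from $f(p_{j+1})$. The points $p_{j-1},p_j,p_{j+1}$ lie on a subpath of the run of length at most $T-2$. By 6.2(a), any translate of $\Sigma_j$ meeting this subpath bounds the same cluster neighbourhood as $\Sigma_j$. It remains to examine the sheets of that neighbourhood.

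- Let $j=2i$. By (8), $p_{j-1}$ lies in the component of $X\setminus N(K')$ containing $x$, while $p_{j+1}\in N(K')$. If $a\ne b$, then $p_{j+1}$ is an interior point. If $a=b$, it lies on $\partial U'$, which is in another orbit than $\Sigma_j$. In both cases $\Sigma_j$ is the only sheet of its orbit separating the two points.
- Let $j=2i+1$. Then $p_{j-1}\in\overline U$, and $p_{j+1}\in U'$ by (8). The only sheets of $N(K)$ which separate these points or contain one of them are $\partial U$ and $\partial U'=\Sigma_j$. The first is in another orbit by 6.2(b).

This proves the claim. Hence each $\widehat\Sigma_j$ separates $\widehat\Sigma_{j-1}$ from $\widehat\Sigma_{j+1}$, and these hyperplanes bound a strictly nested sequence of half-spaces. So at least $l-j-1$ hyperplanes separate $f(p_j)$ from $f(p_l)$ when $j<l$.

Apply this to the geodesic through a base point $o$ and $go$. The points $p_j$ are spaced at most $T$ apart along the run, and $f$ is Lipschitz. Hence
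$$|h(g)|\ge C^{-1}d(o,go)-C,$$
with $C$ independent of $g$. Thus $h$ is a quasi-isometric embedding. Its kernel is finite, and therefore trivial, since $\Gamma''$ is torsion-free. ∎

**6.5. Proof of Theorem A1.** Let $A_n$ have two generators $x_I,y_I$ for each subset $I\subset\{1,\dots,3D\}$ with one or two elements. Two generators commute exactly when their indices are not comparable. Since $D$ is universal, $A_n$ depends only on $n$.

Both $A_n$ and $B$ are graph products of free groups over the same graph. Send the $j$-th generator of $B$ of type $I$ to $y_I^jx_Iy_I^{-j}$. On each vertex group this is an undistorted embedding. By the normal form theorem for graph products [Gr], reduced products of syllables remain reduced, and word length is the sum of the lengths of the syllables. So $B\to A_n$ is an undistorted embedding. Compose it with $h$. ∎

**6.6. Proof of Corollaries A2 and A3.** The group $A_n$ embeds in a finitely generated right-angled Coxeter group [DJ], whose Tits representation is faithful and integral. Since $GL_r(\mathbb Z)$ embeds in $SL_{r+1}(\mathbb Z)$, this gives A2. Every finitely generated right-angled Artin group embeds in a pure braid group [KK2], which gives A3. ∎
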